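\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\wh}{\hat\omega}
\newcommand{\nut}{\tilde\nu}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Pbb}{\mathbb P}
\newcommand{\Rbb}{\mathbb R}
\newcommand{\Sbb}{\mathbb S}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\par\medskip\noindent\underline{#1:}}

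\begin{document}

\title[A stable weak null condition]{Global existence for quasilinear wave systems under a stable weak null condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider symmetric systems of quasilinear wave equations in $3+1$ dimensions with arbitrary quadratic terms of the types $u\,\pa^2u$, $\pa u\,\pa^2u$ and $\pa u\,\pa u$. The principal part need not be diagonal. We prove that small, compactly supported data generate global solutions whenever H\"ormander's asymptotic system satisfies a stable form of the weak null condition. The condition concerns equations in $1+1$ dimensions and allows their solutions to grow. We verify it for a class that includes quasilinear systems obeying the bounded weak null condition of Oliynyk and Olvera-Santamar\'ia, hierarchical systems, and systems whose light cone splits into several sheets. The proof uses no optical functions. Instead, the top order estimate is reduced to the linearized asymptotic system with a transverse diffraction term.
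\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is small data global existence for the systems\footnote{Conventions and standard facts are collected in Appendix \ref{app}.}
\begin{equation}\label{wave}
\Box u=h^{\alpha\beta}(u,\pa u)\pa_\alpha\pa_\beta u+F(u,\pa u),\qquad \Box=\pa_t^2-\Delta,
\end{equation}
where $x\in\Rbb^3$ and $u$ takes values in $\Rbb^N$. The $h^{\alpha\beta}=h^{\beta\alpha}$ are smooth functions with values in the symmetric $N\times N$ matrices, and they vanish at the origin. The function $F(u,p)$ is smooth and vanishes to second order on $\{p=0\}$. We write
\[
h^{\alpha\beta}=a^{\alpha\beta}(u)+b^{\alpha\beta\gamma}(p_\gamma)+O(|u|^2+|p|^2),\qquad F=F_2(p)+O\bigl((|u|+|p|)|p|^2\bigr),
\]
with $a,b$ linear and $F_2$ quadratic. Data are given at $t=2$ and are supported in $|x|\le1$.

Put $r=|x|$, $\omega=x/r$, $q=t-r$, $s=\log(t/2)$ and $\wh=(1,-\omega)$. The ansatz $u\approx U(s,q,\omega)/r$ leads to H\"ormander's \emph{asymptotic system} \cite{Hor}
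\begin{equation}\label{asym}
\pa_sV+\Ac\,\pa_qV=Q(V),\qquad V=\pa_qU,\qquad \Ac=A(U)+B(V),
\end{equation}
in which $\omega$ is a parameter and
\[
A(U)=-\tfrac12a^{\alpha\beta}(U)\wh_\alpha\wh_\beta,\qquad
B(V)=-\tfrac12b^{\alpha\beta\gamma}(V)\wh_\alpha\wh_\beta\wh_\gamma,\qquad
Q(V)=\tfrac12F_2(\wh\otimes V).
\]
The null condition of \cite{Chr,Kl86} corresponds to $A=B=Q=0$. The weak null condition of Lindblad and Rodnianski \cite{LR03} asks only that small solutions of \eqref{asym} be global and grow, with their derivatives, at most exponentially in $s$. The weak null conjecture, see \cite{DP}, expresses the expectation that \eqref{asym} governs the global behavior of \eqref{wave}. We prove that it does, for every system of the form \eqref{wave}, provided that \eqref{asym} is stable in the following sense.

Let $D=q\pa_q$, and let $\|\cdot\|$ be the norm of $L^2(dq)$. A \emph{profile} is a smooth $\Rbb^N$-valued function $W(s,q)$, with $s$ in a compact interval, such that $W=0$ for $q\le1$ and $\pa_qW$ has compact support. Given an integer $k$ and a direction $\omega$, an \emph{$\ep$-solution} on $[0,S]$ is a profile $U$ for which $V=\pa_qU$ and the residual $f=\pa_sV+\Ac\pa_qV-Q(V)$ satisfy
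\begin{equation}\label{epsol}
\sum_{m\le k}\bigl(|D^mV(0,q)|+e^{s/8}|D^mf(s,q)|\bigr)\le\ep\,q^{-1/3}\qquad(q\ge1).
\end{equation}
To such a $U$ and a number $\nu\ge0$ we associate the operators
\begin{gather}
\Mc P=Q'(V)P-B(P)\pa_qV,\notag\\
\Lc_\nu W=(\pa_s+\Ac\pa_q-\Mc)\pa_qW+A(W)\pa_qV+\nu e^{-s}W.\label{Lnu}
\end{gather}
Thus $\Lc_0$ is the linearization of \eqref{asym}. The last term of \eqref{Lnu} is the contribution of the angular Laplacian on a fixed spherical harmonic.

\begin{Def}\label{swn}
The system \eqref{wave} satisfies the \emph{stable weak null condition} if there is a $k$ such that, for every $\delta>0$, there are $\ep_\delta,C_\delta>0$ with the following property. For each $S>0$ there is a smooth family $H(\omega)$, $\omega\in\Sbb^2$, of symmetric matrices that commute with all $h^{\alpha\beta}(u,p)$ and obey
\[
H\ge1,\qquad |H|+|\nabla_\omega H|\le C_\delta e^{\delta S},
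\]
such that, for every $\omega$ and every $\ep_\delta$-solution on $[0,S]$:
\begin{enumerate}[(i)]
\item At each point, the four linear maps sending $P\in\Rbb^N$ to
\[
A(V)P,\qquad B(\pa_qV)P,\qquad B(P)\pa_qV,\qquad Q'(V)P
\]
have norm at most $\delta$ with respect to the norm $|HP|$.
\item For all $\nu\ge0$ and all profiles $W$ on $[s_1,s_2]\subset[0,S]$,
\[
\|q^{-2}\pa_qW(s_2)\|\le C_\delta e^{\delta S}\Bigl(\|q^{-2}\pa_qW(s_1)\|+\int_{s_1}^{s_2}\|q^{-2}\Lc_\nu W\|\,ds\Bigr).
\]
\end{enumerate}
\end{Def}

If $B=0$ and $|V|\le C\ep$ for $\ep$-solutions, then (i) holds with $H=1$. Other choices of $H$ allow some components of $V$ to grow like a small power of $t$. Condition (ii) is a linear stability requirement, and its only purpose is to control the nonlocal term $A(W)\pa_qV$. When $A=0$ it follows from (i) and the energy inequality \eqref{en1}.

Our main result, whose precise form is Theorem \ref{main}, is the following.

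\begin{thm}\label{informal}
If \eqref{wave} satisfies the stable weak null condition, then smooth data that are supported in the unit ball and sufficiently small in a fixed Sobolev space generate a unique global smooth solution. For each $\Theta>0$ and sufficiently small data,
\[
|u|+q|\pa u|\lesssim t^{-1+\Theta}q^{1/2}.
\]
\end{thm}

\subsection{Wave equations satisfying the stable weak null condition}\label{layered}
Following Oliynyk and Olvera-Santamar\'ia \cite{OO}, we say that $\xi'=Q(\xi)$ satisfies the \emph{bounded weak null condition} if its solutions with data in a fixed ball about $0$ exist for $s\ge0$ and are bounded, uniformly in the data and in $\omega$.

Let $\Pbb_0(\omega),\dots,\Pbb_{j_*}(\omega)$ be smooth, mutually orthogonal, symmetric projections that sum to the identity and commute with all $h^{\alpha\beta}(u,p)$. The case $j_*=0$ is allowed. Write $U_j=\Pbb_jU$, $V_j=\Pbb_jV$ and $Q_j=\Pbb_jQ$. We call \eqref{wave} \emph{layered} if there are such projections for which the following hold.
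\begin{enumerate}[(L1)]
\item $A(U)=A(U_0)$ and $Q_0(V)=Q_0(V_0)$. For $j\ge1$, $Q_j$ is the sum of a quadratic form in $V_0,\dots,V_{j-1}$ and a bilinear form in $(V_0,V_j)$.
\item One of the following is true:
\begin{enumerate}[(a)]
\item $A(U)\Pbb_0=\ell(U_0)\Pbb_0$ with $\ell$ scalar, and $\xi'=Q_0(\xi)$ satisfies the bounded weak null condition on the range of $\Pbb_0$;
\item $Q_0=0$ and, for each $\omega$, the matrices $A(U)\Pbb_0$, $U\in\Rbb^N$, commute with one another.
\end{enumerate}
\item Either $B=0$, or $A(U)\Pbb_0=B(V)\Pbb_0=0$, $Q_0=0$ and $B(V)=B(V_0)$.
\end{enumerate}
On the layers $j\ge1$, the symmetric matrices $A$ and $B$ are otherwise arbitrary.

Proposition \ref{verify} shows that layered systems satisfy Definition \ref{swn}. In particular, the bounded weak null condition alone gives global existence for $g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u=F(u,\pa u)$, where $g(0)$ is the Minkowski metric. An example of (b), with $N=3$, is
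\[
\Box u=\ell_1(u)\Delta u+\ell_2(u)\nabla\operatorname{div}u,
\]
where $\ell_1,\ell_2$ are arbitrary linear forms. Its shear and pressure speeds coincide wherever $\ell_2(u)=0$, so its characteristics have variable multiplicity.

\subsection{Prior and related works}
For semilinear systems, global existence beyond the null condition was obtained under algebraic hypotheses in \cite{Al06,KMS}. It was obtained under the bounded weak null condition, near spatial infinity, in \cite{OO}, where the quasilinear case is proposed for future work. The equation $g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u=0$ was treated by Alinhac \cite{Al03} in a special case and by Lindblad \cite{Lin} in general, and the Einstein equations by Lindblad and Rodnianski \cite{LR10}. Other special structures appear in \cite{DLY,Gha,HY}, and lifespan bounds for systems in \cite{MR}. Kadar \cite{Kad} showed that the weak null condition is not sufficient when undifferentiated semilinear terms are admitted.

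The closest results are those of Keir, for systems in which all components share one metric $g(u)$. In \cite{K18} he assumes a hierarchy, on which (L1) is modeled. In \cite{K19} he assumes that solutions of the asymptotic ordinary differential equation stay bounded under exponentially decaying forcing, and our use of $\ep$-solutions follows this idea. The argument of Lemma \ref{shadow} shows that his hypothesis is a consequence of boundedness. Keir admits non-compact data and more general backgrounds, which we do not. On the other hand, his proofs, like those of \cite{Al03,Lin}, are built on the outgoing null cones of the metric. A general system \eqref{wave} has no such family of cones. We know of no published criterion in terms of \eqref{asym} that covers the whole class \eqref{wave}.

\subsection{The method}
Let $v$ be obtained from $u$ by applying homogeneous vector fields. The main obstacle is the term $a^{\alpha\beta}(v)\pa_\alpha\pa_\beta u$ in the equation for $v$. It is of top order, and $\pa^2u$ may decay more slowly than $t^{-1}$, so a direct energy estimate does not give polynomial growth.

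We estimate this term on the time interval $[T^{9/10},T]$ by splitting $v$ according to angular frequency. Frequencies above $T^{3/5}$ cross the light cone quickly and are controlled by Alinhac's ghost weight \cite{Al01}. For lower frequencies, we freeze the coefficients on small spherical caps and expand in spherical harmonics. Each mode then solves an equation for $\Lc_\nu$, to which (ii) applies. The freezing costs one translation derivative. This loss is affordable because, as in \cite{Lin}, we count translations and homogeneous fields separately. Diffraction terms like the one in \eqref{Lnu} are familiar from nonlinear geometrical optics \cite{Hun}.

\subsection{Outlook}
Definition \ref{swn} asks for more than the weak null condition, and we make no claim about the conjecture in its original form. We do not know whether (ii) for $\nu=0$ implies (ii) for all $\nu$. Covering data with $1/r$ tails, as in general relativity, would require a version of Definition \ref{swn} for profiles that do not vanish as $q\to-\infty$.

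\subsection{Overview}
Section \ref{sec2} sets up a bootstrap and shows that $ru$, suitably cut off, is an $O(\ep)$-solution of \eqref{asym}. Section \ref{sec3} improves the bootstrap assumption. Section \ref{sec4}, which is independent of these, verifies Definition \ref{swn} for layered systems. The existence theorem and its corollary are proved in Section \ref{sec5}.

\section{Wave equations near null infinity}\label{sec2}

\subsection{The bootstrap assumption}
In this section and the next, the stable weak null condition is assumed. We fix
\[
K=\max\{16,k+5\},\qquad 0<\Theta\le\tfrac1{100},\qquad\theta=\frac{\Theta}{2K},\qquad0<\delta<\theta .
\]
The letter $C$ denotes constants that depend only on the system and on $K$. Constants implied by $\lesssim$ and $O(\cdot)$ may also depend on $\theta$ and $\delta$, but never on $\ep$ or $T$. We take $\ep$ small, depending on $\theta$ and $\delta$.

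Let $u_{n,m}$ stand for any of the functions $\pa^I\Gamma^Ju$ with $|I|=m$ and $|J|=n$. We call $(n,m)$ its \emph{type} and $n+m$ its \emph{order}. For $n+m\le K$ and $n\le K-1$, set
\[
E_{n,m}(t)^2=\sum\Bigl(\sup_{2\le t'\le t}\|\pa u_{n,m}(t')\|_{L^2}^2+\int_2^t\|q^{-9/16}\pb u_{n,m}\|_{L^2}^2\,dt'\Bigr),
\]
where the sum is over all functions of that type. We consider a smooth solution on $[2,T]$ that vanishes for $q\le1$ and satisfies, for all these $(n,m)$,
\begin{equation}\label{boot}
E_{n,m}(t)\le\ep\,t^{\theta_{n,m}}\quad(2\le t\le T),\qquad\theta_{n,m}=(2n+m+1)\theta\le\Theta .
\end{equation}
By \eqref{KS}, radial integration from $q=1$, and \eqref{Zgain},
\begin{equation}\label{weak}
|\pa^jZ^Ju|\lesssim\ep\,t^{-1+\Theta}q^{1/2-j},\qquad|J|+j\le K-3 .
\end{equation}

\subsection{Expansion formulas}
In the coordinates $(s,q,\omega)$ we have $\pa_s=tL$ and $\pa_q=-\pa_r$, where $L=\pa_t+\pa_r$. Let $\Dc$ denote any of $\pa_s$, $D$, $\Omega_{ij}$. In the region $1\le q\le3t/4$, call a function \emph{regular} if it is bounded together with all of its $\Dc$-derivatives. Examples are $t/r$, $q/t$, $1/q$ and $\omega$. Since
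\[
t\pa_t+r\pa_r=\pa_s+D,\qquad r\pa_t+t\pa_r=(r/t)\pa_s-D,
\]
each $Z$ is a combination of the $\Dc$ with regular coefficients, and conversely. Moreover,
\begin{gather}
\pa_\alpha=\wh_\alpha\pa_q+t^{-1}\textstyle\sum(\text{regular})\,\Dc,\label{dexp}\\
tr\,\Box(\psi/r)=2\pa_s\pa_q\psi+t^{-1}(\pa_s^2-\pa_s)\psi-tr^{-2}\Delta_\omega\psi .\label{boxexp}
\end{gather}
Fix a smooth nonincreasing function $\chi$ that equals $1$ on $(-\infty,\frac12]$ and $0$ on $[\frac34,\infty)$. Put
\begin{equation}\label{Udef}
U=\chi(q/t)\,ru,\qquad V=\pa_qU,\qquad S=\log(T/2),
\end{equation}
and let $f$ be the residual of $U$.

\begin{lem}\label{profile}
The following estimates hold:
\begin{align}
&|\Dc^JU|\lesssim\ep\,t^\Theta q^{1/2},&&|J|\le K-3,\label{Ubd}\\
&\pa^Iu=t^{-1}\wh^I\pa_q^{|I|}U+O\bigl(\ep\,t^{-2+\Theta}q^{3/2-|I|}\bigr),&&|I|\le2,\label{uexp}\\
&|\Dc^Jf|\lesssim\ep\,t^{-1/8}q^{-1/3},&&|J|\le K-5.\label{fbd}
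\end{align}
\end{lem}

\begin{proof}
The first bound follows from \eqref{weak}. For $q\le t/2$ we have $u=U/r$, and \eqref{uexp} follows from \eqref{dexp}, $\pa_q=q^{-1}D$ and $r^{-1}-t^{-1}=q/(rt)$. It remains valid after up to $K-5$ fields $\Dc$ are applied. For $q\ge t/2$, every term of \eqref{uexp} is as small as the error.

Now multiply \eqref{wave} by $tr/2$ and insert \eqref{boxexp} and \eqref{uexp}. For $q\le t/2$, the linear terms that are absent from \eqref{asym} are $O(\ep t^{-1+\Theta}q^{1/2})$. The absent quadratic terms are $O(\ep^2t^{-1+2\Theta})$, and the terms of higher degree are $O(\ep^3t^{-1+3\Theta})$. For $t/2\le q\le3t/4$, each term in the definition of $f$ is $O(\ep t^{2\Theta}q^{-1/2})$. The same bounds hold for the $\Dc$-derivatives. Hence $|\Dc^Jf|\lesssim\ep t^{-1+3\Theta}q^{1/2}$, and \eqref{fbd} follows because $q\le t$ and $3\Theta<1/24$.
\end{proof}

For small $\ep$, therefore, $U(\cdot,\cdot,\omega)$ is an $\ep_\delta$-solution on $[0,S]$ for every $\omega$, and (i) and (ii) are available. Since $H$ commutes with $A$ and $B$, condition (i) gives
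\begin{equation}\label{Abd}
|\pa_q\Ac|\le2\delta,\qquad|\Ac|\le2\delta q,\qquad|H\Mc H^{-1}|\le2\delta .
\end{equation}

\section{Reduction to the asymptotic system}\label{sec3}

In this section $T$ is large and $T_1=T^{9/10}$. Given a type $(n,m)$, we put $\sigma=1$ if $m=0<n$, and $\sigma=0$ otherwise.

\subsection{Improved decay}

\begin{prop}\label{decay}
For $2\le t\le T$, $j\le2$ and $|J|\le K-8$,
\begin{equation}\label{strong}
|\pa^jZ^Ju|\lesssim\ep\,T^{C\delta}t^{-1}q^{3/4-j}.
\end{equation}
\end{prop}

\begin{proof}
Let $Y$ be a product of $n$ of the fields $\pa_s,\Omega_{ij}$. Put $U_{(n)}=YU$ and $V_{n,m}=D^mYV$, and define
\[
y_{n,m}=\ep^{-1}\sup_{s\le S,\ \omega}\ \sum\|q^{-1/4}V_{n,m}\| .
\]
We show that $y_{n,m}\lesssim T^{C\delta}$ for $n+m\le K-5$, by induction on $(n,m)$ in lexicographic order. The values at $s=0$ are controlled by \eqref{Ubd}.

Write $\Ac\pa_qV=(\Ac/q)DV$, and note that $D(U_{(n)}/q)=V_{n,0}-U_{(n)}/q$. By \eqref{Hardy}, both $\|q^{-1/4}U_{(n)}/q\|$ and $\sup q^{1/4}|U_{(n)}/q|$ are at most $C\ep y_{n,0}$, so we count $U_{(n)}/q$ as a factor of type $(n,0)$. Applying $D^mY$ to the equation for $V$, we find that $P=V_{n,m}$ solves
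\begin{equation}\label{commasym}
\pa_sP+\Ac\pa_qP=\Nc P-\sigma A(U_{(n)})\pa_qV+R .
\end{equation}
Here $\Nc=\frac12Q'(V)$ for the type $(0,0)$, $\Nc=Q'(V)-D(\Ac/q)$ for the type $(0,1)$, and $\Nc=\Mc-mD(\Ac/q)$ otherwise. In all cases $|H\Nc H^{-1}|\le C\delta$, by (i) and \eqref{Abd}.

The remainder $R$ consists of $D^mYf$ and of products of two factors with bounded coefficients. The first factor has a type $(n_1,m_1)\ne(n,m)$ with $n_1\le n$ and $m_1\le m$. The second has order at most $n+m$, and its type precedes $(n,m)$. We estimate the first factor by \eqref{Sob}. This brings in the type $(n_1,m_1+1)$, which precedes or equals $(n,m)$, with the power $1/2$. Thus
\[
\|q^{-1/4}R\|\lesssim\ep\,T^{C\delta}(1+y_{n,m})^{1/2}.
\]

If $\sigma=1$, then \eqref{commasym} reads $\Lc_0U_{(n)}=R$, so (ii) and \eqref{Hardy} give
\[
\|q^{-3}U_{(n)}\|\lesssim\ep\,T^{C\delta}(1+y_{n,0})^{1/2}.
\]
The types $(0,m)$ have already been treated, so $|\pa_qV|\lesssim T^{C\delta}q^{-5/4}$. By H\"older's inequality,
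\[
\|q^{-1/4}A(U_{(n)})\pa_qV\|\lesssim T^{C\delta}\|q^{-3}U_{(n)}\|^{1/7}\|q^{-5/4}U_{(n)}\|^{6/7}\lesssim\ep\,T^{C\delta}(1+y_{n,0})^{13/14}.
\]
For either value of $\sigma$, the inequality \eqref{en1} applied to $HP$ now yields
\[
y_{n,m}\lesssim T^{C\delta}(1+y_{n,m})^{13/14},
\]
which completes the induction.

By \eqref{Hardy}, we obtain $|\Dc^JU|\lesssim\ep T^{C\delta}q^{3/4}$ for $|J|\le K-6$. With \eqref{Zgain}, this proves \eqref{strong} for $q\le t/2$. For $q\ge t/2$, \eqref{strong} follows from \eqref{weak}.
\end{proof}

\subsection{The differentiated system}

\begin{lem}\label{commuted}
For $v=u_{n,m}$ and $T_1\le t\le T$,
\begin{gather}
\Box v-h^{\alpha\beta}\pa_\alpha\pa_\beta v=\Tc+\sigma\,a^{\alpha\beta}(v)\pa_\alpha\pa_\beta u+R,\label{veq}\\
\|R\|_{L^2}\lesssim\ep\,t^{-1}T^{\theta_{n,m}-\theta/4+C\delta},\label{Rbd}\\
\Tc=t^{-1}\sum\Nc\,\pa_tu_{n,m}+O\Bigl(t^{-1+\Theta}q^{-1/2}\sum|\pb u_{n,m}|+t^{-2+\Theta}q^{1/2}\sum|\pa u_{n,m}|\Bigr).\label{Texp}
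\end{gather}
The matrices $\Nc$ satisfy $|H\Nc H^{-1}|\le C\delta$ and $|\Nc|\lesssim t^\Theta q^{-1/2}$. If $\sigma=1$, then only $v$ occurs on the right of \eqref{Texp}, and the first term is $2t^{-1}\Mc\pa_tv$.
\end{lem}

\begin{proof}
Commute \eqref{wave} with $\pa^I\Gamma^J$. The quadratic terms have the forms
\[
u_{n_1,m_1}\pa^2u_{n_2,m_2},\qquad\pa u_{n_1,m_1}\pa^2u_{n_2,m_2},\qquad\pa u_{n_1,m_1}\pa u_{n_2,m_2},
\]
where $n_1+n_2\le n$ and $m_1+m_2=m$. Those that contain $\pa^2v$ belong to the left side of \eqref{veq}. We let $\Tc$ collect the terms
\begin{gather*}
a^{\alpha\beta}(\pa u)\pa_\alpha\pa_\beta u_{n,m-1},\qquad b^{\alpha\beta\gamma}(\pa_\gamma\pa u)\pa_\alpha\pa_\beta u_{n,m-1},\\
b^{\alpha\beta\gamma}(\pa_\gamma v)\pa_\alpha\pa_\beta u,\qquad F_2'(\pa u)\pa v,
\end{gather*}
with the constant coefficients that they receive from Leibniz's rule. If $\sigma=1$, then $\Tc$ is exactly the sum of the last two. Substituting $\pa_\alpha=\wh_\alpha\pa_t+\pb_\alpha$ in the factor of highest order and \eqref{uexp} in the other, we obtain \eqref{Texp}. Each $\Nc$ is a bounded multiple of one of the maps in (i).

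In each remaining quadratic term, one of the two types has order at most $K/2\le K-8$, and we apply \eqref{strong} to the corresponding factor. There are three cases.
\begin{itemize}
\item That factor is $u_{n_1,0}$, with no derivative $\pa$. Then $n_2\le n-1$ and $m_2=m$, and by \eqref{Zgain},
\[
\|q^{3/4}\pa^2u_{n_2,m}\|_{L^2}\le\|\pa^2u_{n_2,m}\|_{L^2}^{1/4}\|q\,\pa^2u_{n_2,m}\|_{L^2}^{3/4}\lesssim\ep\,T^{\frac14\theta_{n-1,m+1}+\frac34\theta_{n,m}} .
\]
The exponent equals $\theta_{n,m}-\theta/4$.
\item The other factor is $u_{n_1,0}$, with no derivative $\pa$. It is then multiplied by $O(T^{C\delta}t^{-1}q^{-5/4})$, and \eqref{Hardy3} applies. We have $\theta_{n_1,0}\le\theta_{n,m}-\theta$, except for the term that is displayed in \eqref{veq}.
\item Otherwise, the first factor is $O(T^{C\delta}t^{-1})$ and the other is of the form $\pa u_{n',m'}$ with $n'\le n$ and $n'+m'\le n+m$. Since the terms of $\Tc$ have been removed, $\theta_{n',m'}\le\theta_{n,m}-\theta$.
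\end{itemize}

A term of higher degree is a bounded function times at least three factors $\pa^ju_{n',m'}$. Either one of these has $j=2$, or two have $j=1$. We apply \eqref{weak} to all factors except one for which $n'+m'$ is largest. If that factor has $j\le1$, the others contribute $O(t^{-2+2\Theta}q^{j-1})$, and we use \eqref{Hardy3} when $j=0$. If it has $j=2$ and $n'<n$, they contribute $O(t^{-2+2\Theta}q)$, and we use \eqref{Zgain}. If it has $j=2$, $n'=n$ and $m'<m$, then another factor carries a translation, and they contribute $O(t^{-2+2\Theta})$. In each case the $L^2$ norm is $O(\ep t^{-2+3\Theta})$.
\end{proof}

\subsection{The diffractive estimate}

\begin{prop}\label{diffr}
If $v=u_{n,0}$ and $1\le n\le K-1$, then
\[
\int_{T_1}^T\|a^{\alpha\beta}(v)\pa_\alpha\pa_\beta u\|_{L^2}\,dt\lesssim\ep\,T^{\theta_{n,0}-\theta/32+C\delta}.
\]
\end{prop}

\begin{proof}
Integrals with respect to $ds=dt/t$ are taken over $T_1\le t\le T$. Put
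\begin{gather*}
\psi=\chi(q/t)\,rv,\qquad P=\tfrac12(\pa_t-\pa_r)\psi=\pa_q\psi+\tfrac12L\psi,\\
\Gc=\sum_{|I|\le1}\bigl(\|q^{-1}\pb\pa^Iv\|_{L^2}+t^{-1}\|\pa\pa^Iv\|_{L^2}\bigr).
\end{gather*}
The Cauchy--Schwarz inequality and \eqref{boot} for the types $(n,0)$ and $(n,1)$ give
\begin{equation}\label{Gint}
\int\Gc\,ds\lesssim\ep\,T^{-9/20+\Theta},
\end{equation}
while \eqref{Hardy3} gives
\begin{equation}\label{Gpsi}
\tn{q^{-1}L\psi}+t^{-1}\tn{q^{-1}\nabla_\omega\psi}+t^{-1}\tn{q^{-1}\psi}\lesssim\Gc .
\end{equation}

\step{The equation for $P$} We claim that
\begin{equation}\label{Peq}
(\pa_s+\Ac\pa_q-\Mc)P+A(\psi)\pa_qV-\frac t{2r^2}\Delta_\omega\psi=g,\qquad\tn{q^{-2}g}\lesssim t\|R\|_{L^2}+T^{2\Theta}\Gc .
\end{equation}
Indeed, $\pa_sP-\frac t{2r^2}\Delta_\omega\psi=\frac{tr}2\Box(\chi v)$ by \eqref{boxexp}. For $q\le t/2$, the claim follows from \eqref{veq}, \eqref{Texp}, \eqref{Ubd} and the expansions
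\begin{align*}
P&=r\pa_tv+O(r|\pb v|+|v|),\qquad\pa_qP=r\pa_t^2v+O(r|\pb\pa v|+|\pa v|),\\
\tfrac t2h^{\alpha\beta}\pa_\alpha\pa_\beta v&=-\Ac\pa_t^2v+O\bigl(t^\Theta q^{1/2}|\pb\pa v|+t^{-1+2\Theta}q^{3/2}|\pa^2v|\bigr),\\
\tfrac t2a^{\alpha\beta}(v)\pa_\alpha\pa_\beta u&=-A(v)\pa_qV+O\bigl(t^{-1+\Theta}q^{-1/2}|v|\bigr),
\end{align*}
the last two of which come from \eqref{uexp}. For $t/2\le q\le3t/4$, each term of $g$ is bounded by a multiple of
\[
rt|R|+rT^\Theta\bigl(t^{1/2}|\pa^2v|+|\pa v|+|v|/q\bigr),
\]
and there $q^{-2}\lesssim t^{-2}$.

\step{Freezing the direction} Choose smooth functions $\zeta_i$ on $\Sbb^2$ with $\sum\zeta_i^2=1$ and $|\nabla_\omega^l\zeta_i|\lesssim T^{l/10}$ for $l\le2$. Their supports are to have bounded overlap and to lie within distance $T^{-1/10}$ of points $\omega_i$. For a family indexed by $i$, the norm $\tn{\cdot}$ includes an $\ell^2$ sum over $i$.

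By \eqref{Ubd}, the $\omega$-gradients of $\Ac$, $\Mc$ and $A(\cdot)\pa_qV$ are $O(T^\Theta q^{1/2})$. Hence $(\zeta_iP,\zeta_i\psi)$ solves \eqref{Peq} with these three coefficients evaluated at $\omega_i$, and with a right side $g_i$ such that
\begin{equation}\label{gi}
\tn{q^{-2}g_i}\lesssim t\|R\|_{L^2}+T^{1/5}\Gc+\ep\,T^{-1/10+2\Theta}.
\end{equation}
The second term accounts for the commutator $[\Delta_\omega,\zeta_i]$, by \eqref{Gpsi}. The third accounts for the change of coefficients, since $\tn{\pa_qP}+\tn{P}+\tn{\psi/q}\lesssim\ep T^\Theta$.

\step{Low angular frequencies} Let $\Pi$ be the spectral projection of $-\Delta_\omega$ onto $[0,T^{6/5}]$. It commutes with the frozen coefficients. Put
\[
\psi_i=\Pi(\zeta_i\psi),\qquad W_i=\int_1^q\Pi(\zeta_iP)\,dq' .
\]
Then $\pa_q(W_i-\psi_i)=\frac12\Pi(\zeta_iL\psi)$, so \eqref{Hardy} and \eqref{Gpsi} give
\begin{equation}\label{Wpsi}
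\tn{q^{-2}(W_i-\psi_i)}\lesssim\Gc .
\end{equation}
With all coefficients evaluated at $\omega_i$,
\begin{multline*}
\Bigl(\Lc_0-\frac1{2t}\Delta_\omega\Bigr)W_i=\Pi g_i+A(W_i-\psi_i)\pa_qV\\
-\frac1{2t}\Delta_\omega(W_i-\psi_i)+\Bigl(\frac t{2r^2}-\frac1{2t}\Bigr)\Delta_\omega\psi_i .
\end{multline*}
On the range of $\Pi$, the operator $t^{-1}\Delta_\omega$ has norm at most $T^{3/10}$. Also, $tr^{-2}-t^{-1}=O(q/t^2)$ on the support of $\psi$. The last three terms are therefore $O(T^{3/10}\Gc)$ in the norm $\tn{q^{-2}\cdot}$.

Since $t=2e^s$, the operator on the left acts on spherical harmonics of degree $l$ as $\Lc_\nu$ with $\nu=l(l+1)/4$. We apply (ii), starting at $t=T_1$, to each coefficient of $W_i$ in an orthonormal basis of harmonics. We then sum over the harmonics and over $i$ by Minkowski's inequality. The initial norm is $O(\ep T_1^{\theta_{n,0}})$, and $\theta_{n,0}\ge3\theta$. Using \eqref{Rbd}, \eqref{Gint} and \eqref{gi}, we obtain
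\[
\tn{q^{-2}\pa_qW_i}\lesssim\ep\,T^{\theta_{n,0}-\theta/4+C\delta},\qquad T_1\le t\le T .
\]
By \eqref{Hardy}, \eqref{Wpsi} and \eqref{Gint}, the same bound holds for $\int\tn{q^{-3}\psi_i}\,ds$.

\step{High angular frequencies and conclusion} By \eqref{Gpsi} and \eqref{Gint},
\[
\int\tn{q^{-3}(1-\Pi)(\zeta_i\psi)}\,ds\le T^{-3/5}\int\tn{q^{-3}\nabla_\omega(\zeta_i\psi)}\,ds\lesssim T^{2/5}\int\Gc\,ds+\ep\lesssim\ep .
\]
Moreover, $\|q^{-3}(1-\chi)v\|_{L^2}\lesssim\Gc$. Adding the three contributions gives
\[
\int\|q^{-3}v\|_{L^2}\,ds\lesssim\ep\,T^{\theta_{n,0}-\theta/4+C\delta}.
\]
By \eqref{strong} and H\"older's inequality, the integral in the proposition is bounded by a multiple of
\[
T^{C\delta}\int\|q^{-5/4}v\|_{L^2}\,ds\le T^{C\delta}\Bigl(\int\|q^{-3}v\|_{L^2}\,ds\Bigr)^{1/8}\Bigl(\int\|q^{-1}v\|_{L^2}\,ds\Bigr)^{7/8}.
\]
The last integral is $O(\ep T^{\theta_{n,0}+\delta})$ by \eqref{Hardy3}, and the proposition follows.
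\end{proof}

\subsection{The energy estimate}

\begin{prop}\label{energy}
For every type in \eqref{boot}, $E_{n,m}(T)\lesssim\ep\,T^{\theta_{n,m}-\theta/32+C\delta}$.
\end{prop}

\begin{proof}
By \eqref{boot}, $E_{n,m}(T_1)\le\ep T^{\theta_{n,m}-\theta/10}$, so it is enough to consider $T_1\le t\le T$. Define
\[
G=(1+q^{-1/8})\bigl(1+\chi(qT^{-1/4})H^2\bigr),\qquad M^{\alpha\beta}=G(\eta^{\alpha\beta}-h^{\alpha\beta}),
\]
where $\eta=\operatorname{diag}(1,-1,-1,-1)$. The matrix $G$ and its derivatives commute with $h^{\alpha\beta}$, so the $M^{\alpha\beta}$ are symmetric. We have
\[
1\le G\lesssim T^{2\delta},\qquad\tfrac18q^{-9/8}\le-\pa_tG\lesssim T^{2\delta}q^{-1},\qquad|\pb G|\lesssim T^{2\delta}t^{-1}\mathbf 1_{q\le T^{1/4}},\qquad LG=0 .
\]
For $v=u_{n,m}$, let $e(v)=\langle M^{00}\pa_tv,\pa_tv\rangle-\langle M^{ij}\pa_iv,\pa_jv\rangle$. Since $h$ is small, $e(v)$ is comparable to $\sum_\alpha\langle G\pa_\alpha v,\pa_\alpha v\rangle$, with absolute constants. Integrating by parts and writing $\pa_\alpha=\wh_\alpha\pa_t+\pb_\alpha$, we obtain
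\begin{multline}\label{enid}
\frac d{dt}\int e(v)\,dx=\int\Bigl[2\langle G\pa_tv,\Box v-h^{\alpha\beta}\pa_\alpha\pa_\beta v\rangle+\wh_\alpha\wh_\beta\langle(\pa_tM^{\alpha\beta})\pa_tv,\pa_tv\rangle\\
-\langle(\pa_tM^{ij})\pb_iv,\pb_jv\rangle+2\langle(\pb_iM^{i\beta})\pa_\beta v,\pa_tv\rangle\Bigr]dx .
\end{multline}
Call a term \emph{negligible} if it is bounded by a multiple of
\[
T^{2\delta}t^{-1}|\pa v|\sum\bigl(T^{-1/10}|\pa u_{n,m}|+T^{1/4}q^{-9/16}|\pb u_{n,m}|\bigr).
\]
We examine the four terms of \eqref{enid}, beginning with the last.

The fourth term equals
\[
-2\langle(\pb_iG)\pb_iv,\pa_tv\rangle-2\langle\pb_i(Gh^{i\beta})\pa_\beta v,\pa_tv\rangle,
\]
because $\omega^i\pb_iG=LG=0$. It is negligible, since $|\pb h|+|h|/t\lesssim t^{-3/2+\Theta}$.

In the third term, $-\pa_tM^{ij}=(\pa_tG)(\delta^{ij}+h^{ij})+G\pa_th^{ij}$. The first part contributes at most $-\frac1{16}q^{-9/8}|\pb v|^2$. The second part is negligible, since $|\pa h|\lesssim t^{-1+\Theta}q^{-1/2}$.

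In the second term, $\wh_\alpha\wh_\beta\pa_tM^{\alpha\beta}=-\wh_\alpha\wh_\beta\pa_t(Gh^{\alpha\beta})$. For $q\ge\frac12T^{1/4}$, this is $O(T^{2\delta}t^{-1+\Theta}q^{-1/2})$, and the term is negligible. For $q\le\frac12T^{1/4}$, we have $|G^{-1}\pa_tG|\le q^{-1}$, and \eqref{uexp} and \eqref{Abd} give
\[
q^{-1}|\wh_\alpha\wh_\beta h^{\alpha\beta}|+|\wh_\alpha\wh_\beta\pa_th^{\alpha\beta}|\le C\delta t^{-1}+O(t^{-3/2+2\Theta}).
\]
The second term is thus at most $C\delta t^{-1}e(v)$, up to negligible terms.

In the first term we insert \eqref{veq}. By \eqref{Texp}, the contribution of $\Tc$ is negligible for $q\ge\frac12T^{1/4}$. For $q\le\frac12T^{1/4}$, the form $\langle G\,\cdot,\cdot\rangle$ is comparable to $|H\cdot|^2$, so this contribution is at most $C\delta t^{-1}\sum e(u_{n,m})$, up to negligible terms.

Summing over all $v$ of type $(n,m)$ and writing $\Ec^2=\sum\int e(v)\,dx$, we arrive at
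\[
\frac d{dt}\Ec^2+\frac1{16}\sum\|q^{-9/16}\pb v\|_{L^2}^2\le\frac{C\delta}t\Ec^2+\Ec\,\mathcal S,
\]
where
\begin{multline*}
\mathcal S\lesssim T^{2\delta}\sum\Bigl(\|R\|_{L^2}+\sigma\|a^{\alpha\beta}(v)\pa_\alpha\pa_\beta u\|_{L^2}\\
+t^{-1}T^{-1/10}\|\pa v\|_{L^2}+t^{-1}T^{1/4}\|q^{-9/16}\pb v\|_{L^2}\Bigr).
\end{multline*}
By \eqref{boot} and the Cauchy--Schwarz inequality, the last two summands have integral $O(\ep)$ over $[T_1,T]$. The first two are controlled by \eqref{Rbd} and Proposition \ref{diffr}. Hence
\[
\Ec(T_1)+\int_{T_1}^T\mathcal S\,dt\lesssim\ep\,T^{\theta_{n,m}-\theta/32+C\delta}.
\]
Gr\"onwall's inequality bounds $\sup\Ec$, and a further integration bounds the spacetime term.
\end{proof}

\section{Stability of the asymptotic system}\label{sec4}

In this section, $C$ depends only on the system, and $\nut=\nu e^{-s}$.

\subsection{Two lemmas}
The first lemma uses the change of variables by the asymptotic flow from \cite{OO}.

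\begin{lem}\label{shadow}
Suppose that $\xi'=Q(\xi)$ satisfies the bounded weak null condition and that $\ep$ is small. If $\xi'=Q(\xi)+f$ on $[0,S]$ and $|\xi(0)|+e^{s/8}|f(s)|\le\ep$, then $|\xi|\le C\ep$.
\end{lem}

\begin{proof}
By homogeneity, the flow $\Phi_s$ is defined for all $s\ge0$ and satisfies $|\Phi_s(z)|\le C|z|$. The variational equation then gives $|\Phi_s'(z)^{-1}|\le e^{C|z|s}$. Solve $z'=\Phi_s'(z)^{-1}f$ with $z(0)=\xi(0)$. As long as $|z|\le20\ep$, we have $|z'|\le\ep e^{-s/16}$, and therefore $|z|\le17\ep$. So $z$ exists on $[0,S]$, and $\xi(s)=\Phi_s(z(s))$ by uniqueness.
\end{proof}

The second lemma is a trace estimate that is uniform in the angular frequency. One of its multipliers is the outgoing derivative, as in the $r^p$ method of \cite{DR}.

\begin{lem}\label{goursat}
For each $\kappa\in(0,\frac14]$ there are $\ep_1,C_\kappa>0$ with the following property. Let $X=\pa_s+\lambda\pa_q$, where $\lambda$ is smooth and scalar with $|\lambda_q|\le\ep_1$, and let $q=\gamma(s)$ be an integral curve of $X$. Let $W$ be a smooth solution of
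\[
X\pa_qW+\nut W=0\quad\text{in }\{q\ge\gamma(s),\ s_1\le s\le s_2\},\qquad W|_{s=s_1}=0,
\]
and put $\Psi(s)=W(s,\gamma(s))$. If $\varpi(s)>0$ and $\varpi'\le-3\kappa\varpi$, then
\[
\int\varpi\sup_qW^2\,ds\le C_\kappa\int\varpi\,(\Psi^2+\Psi'^2)\,ds .
\]
\end{lem}

\begin{proof}
If $\nu=0$, then $W=\Psi$. Assume that $\nu>0$. It suffices to work between $\gamma$ and a second integral curve, with constants independent of the latter. If $\Xi\ge0$ vanishes at $s=s_1$, then integration by parts gives
\begin{equation}\label{Xpos}
\iint\varpi\,X\Xi\ge(3\kappa-\ep_1)\iint\varpi\,\Xi .
\end{equation}
Put $P=\pa_qW$, $d=q-\gamma(s)$, $x=\nut d$, $w_1=d\,x^{-\kappa}$ and $w_2=(1+x^\kappa)^{-1}$. Since $|Xd|\le\ep_1d$, we have, for small $\ep_1$,
\[
Xw_1\le(\kappa+\ep_1)w_1,\qquad X(\nut w_2)\le-\tfrac12\nut w_2,\qquad\pa_qw_2=-\kappa w_2^2/w_1 .
\]
Define
\[
I_1=\iint\varpi w_1P^2,\qquad I_2=\iint\varpi\nut w_2W^2,\qquad I_3=\int\varpi\sup_qW^2,
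\]
and let $I_0=\int\varpi(\Psi^2+\Psi'^2)$.

The equation implies that
\[
X(w_1P^2)+\pa_q(\nut w_1W^2)=(Xw_1)P^2+(1-\kappa)\nut x^{-\kappa}W^2 .
\]
Multiply by $\varpi$, integrate, and use \eqref{Xpos} and $w_1|_{d=0}=0$. Splitting the last term at $x=x_0\in(0,1)$ gives
\begin{equation}\label{I1}
\kappa I_1\le2x_0^{1-\kappa}I_3+(1+x_0^{-\kappa})I_2 .
\end{equation}

Next, $\pa_q(XW)=-\nut W+\lambda_qP$, and hence
\begin{multline*}
\pa_q\bigl(w_2(XW)^2\bigr)+X(\nut w_2W^2)-X(\nut w_2)W^2\\
=(\pa_qw_2)(XW)^2+2\lambda_qw_2P\,XW\le\ep_1^2\kappa^{-1}w_1P^2 .
\end{multline*}
On $\gamma$ we have $XW=\Psi'$ and $w_2=1$, so
\begin{equation}\label{I2}
\tfrac12I_2\le I_0+\ep_1^2\kappa^{-1}I_1 .
\end{equation}

Finally, $\int_{x\le1}w_1^{-1}dq=\kappa^{-1}$, so that $|W|\le|\Psi|+(\kappa^{-1}\int w_1P^2dq)^{1/2}$ for $x\le1$. For $x\ge1$, we integrate
\[
|\pa_qW^2|\le w_1P^2+w_1^{-1}W^2\le w_1P^2+2\nut w_2W^2 .
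\]
This gives $I_3\le C_\kappa(I_0+I_1+I_2)$. Inserting this into \eqref{I1} and choosing $x_0$ small, we get $I_1\le C_\kappa(I_0+I_2)$. For small $\ep_1$, \eqref{I2} then bounds $I_2$, and with it $I_1$ and $I_3$, by $C_\kappa I_0$.
\end{proof}

\subsection{Layered systems}

\begin{prop}\label{verify}
Every layered system satisfies the stable weak null condition with $k=2$. Moreover, its $\ep$-solutions satisfy $|V_0|\le C\ep$ when $\ep$ is small.
\end{prop}

\begin{proof}
Fix $\omega$ and an $\ep$-solution on $[0,S]$.

\step{The bottom layer} In both cases of (L2), the range of $\Pbb_0$ has an orthonormal basis in which $\Ac$ is diagonal, with entries $\lambda_I=\ell_I(U_0)$. Let $X_I=\pa_s+\lambda_I\pa_q$, and let $\gamma_I(s,\rho)$ be its integral curve with $\gamma_I(0,\rho)=\rho$. Along these curves, Lemma \ref{shadow} in case (a), and direct integration in case (b), give $|V_0|\le C\ep$.

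It follows that $|\pa_q\lambda_I|+|\lambda_I|/q\le C\ep$, and that $\gamma_I/\rho$ and $\pa_\rho\gamma_I$ lie between $e^{-C\ep s}$ and $e^{C\ep s}$. Integrating the equations for $q^{1/3}V_0$ and $q^{4/3}\pa_qV_0$ along the curves, we find
\begin{equation}\label{V0bd}
|V_0|+|DV_0|\le C\ep\,e^{C\ep s}q^{-1/3}.
\end{equation}
In case (b), $V_0^I(s,\gamma_I)=V_0^I(0,\rho)+\int_0^sf^I(s',\gamma_I)\,ds'$, and so \eqref{epsol} also gives
\begin{equation}\label{BV}
\bigl|\pa_\rho\bigl[V_0^I(s,\gamma_I(s,\rho))\bigr]\bigr|\le C\ep\,\rho^{-4/3}.
\end{equation}
If $B\ne0$, then $\pa_sV_0=\Pbb_0f$ by (L3), so $|D^mV_0|\le C\ep q^{-1/3}$ for $m\le2$. Thus $|\pa_q\Ac|+|\Ac|/q\le C\ep$ on all layers.

\step{Condition (i)} We claim that $\|q^{-1/4}D^mV_j\|\le C\ep e^{C\ep s}$ for $m\le2$, and argue by induction on $(j,m)$ in lexicographic order. By (L1), $P=D^mV_j$ satisfies
\[
\pa_sP+\Ac\pa_qP=O(\ep|P|)+D^m\Pbb_jf+R .
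\]
Here $R$ is a sum of products of two factors, each of which is $U_0/q$ or a $D^{m'}V_{j'}$ that has been estimated earlier. In each product, one factor is pointwise at most $C\ep e^{C\ep s}$, by the bounds for the bottom layer or by \eqref{Sob} and the inductive hypothesis. The claim follows from \eqref{en1}. By \eqref{Sob},
\begin{equation}\label{Vall}
|V|+|DV|\le C_1\ep\,e^{C_1\ep s}
\end{equation}
for some constant $C_1$.

The maps $Q'(V)$ and $B(\cdot)\pa_qV$ are block lower triangular. Their diagonal blocks are $O(\ep)$, and the other blocks are $O(\ep e^{C_1\ep S})$. With
\[
H=\sum_je^{(j_*-j)C_1\ep S}\,\Pbb_j,
\]
all four maps in (i) have norm at most $C\ep$. This proves (i) for small $\ep$.

\step{Reduction of (ii) to the bottom layer} Let $g=\Lc_\nu W$ and $P=\pa_qW$. For $j\ge1$, (L1), (L3) and \eqref{Vall} give
\[
\pa_sP_j+\Ac\pa_qP_j+\nut W_j=g_j+O(\ep|P_j|)+O\Bigl(\ep e^{C\ep s}\Bigl(\frac{|W_0|}q+\sum_{j'<j}|P_{j'}|\Bigr)\Bigr).
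\]
By \eqref{en1}, \eqref{Hardy} and induction on $j$, it is enough to prove (ii) for the closed equation satisfied by $W_0$, with an exponential rate that is as small as we wish when $\ep$ is small. We drop the subscript $0$ and write
\[
\Kc=\|q^{-2}P(s_1)\|+\int_{s_1}^{s_2}\|q^{-2}g\|\,ds .
\]

\step{Case (a)} Here $X=\pa_s+\lambda\pa_q$ with $\lambda=\ell(U)$, and $\Mc=Q'(V)=O(\ep)$. We have
\[
XP+\nut W+\ell(W)V_q=\Mc P+g,\qquad XV_q=(\Mc-\lambda_q)V_q+f_q .
\]
Define $\phi$ by $X\phi=\lambda_q\phi+\ell(W)$ and $\phi|_{s=s_1}=0$. It vanishes for $q\le1$ and is independent of $q$ for large $q$. Put
\[
\tilde W=W+\phi V,\qquad\tilde P=P+\phi V_q,\qquad z=\nut\phi+\ell(\tilde P),\qquad\tilde g=\Mc\tilde P+\phi f_q+g .
\]
The first two are good unknowns in the sense of Alinhac \cite{Al89}. The third imitates the renormalization of Raychaudhuri's equation in \cite{KR}. Direct computation gives $X\tilde P+\nut W=\tilde g$ and $\tilde W_q=\tilde P+\phi_qV$, and then
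\begin{align*}
X\phi_q&=\ell(\tilde P),\\
X\tilde W_q+\nut\tilde W&=\tilde g+zV+\phi_q\,XV,\\
Xz+z&=\lambda_qz+(1-\lambda_q)\ell(\tilde P)+\ell(\tilde g).
\end{align*}
The growing coefficient $V_q$ no longer appears. Let
\[
\Ec^2=\|q^{-2}\tilde W_q\|^2+\ep\|q^{-2}\phi_q\|^2+\ep\|q^{-2}z\|^2 .
\]
We have $|V|+|XV|+q|f_q|\le C\ep$. By \eqref{Hardy}, therefore,
\[
\|q^{-2}\tilde P\|\le C\Ec,\qquad\|q^{-2}\tilde g\|\le C\sqrt\ep\,\Ec+\|q^{-2}g\| .
\]
The term $z$ on the left of the third equation has a favorable sign, so \eqref{en1} yields
\[
\Ec'\le C\sqrt\ep\,\Ec+C\|q^{-2}g\| .
\]
Since $\Ec(s_1)\le C\|q^{-2}P(s_1)\|$, it follows that $\Ec\le Ce^{C\sqrt\ep S}\Kc$. Finally, $P=\tilde P-\phi V_q$, so \eqref{V0bd} and \eqref{Hardy} give $\|q^{-2}P\|\le Ce^{C\sqrt\ep S}\Kc$.

\step{Case (b)} Now
\[
X_IP^I+\nut W^I=g^I+\hat g^I,\qquad\hat g^I=-\ell_I(W)\pa_qV^I .
\]
Fix $\kappa\in(0,\frac14]$, and define
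\[
[W]^2=\int_{s_1}^{s_2}e^{-4\kappa s}\sup_qq^{-5}|W|^2\,ds .
\]
This is finite because $W$ is bounded. Write $W=\hat W+\check W$, where $\hat W$ solves the equations with source $\hat g$ alone and vanishes for $s=s_1$ and for $q\le1$. It is constructed below. By \eqref{en1} and \eqref{Hardy},
\[
[\check W]\le C_\kappa e^{C\ep S}\Kc .
\]

Fix $I$, omit it from the notation, and use the coordinates $(s,\rho)$, with $\mu=\pa_\rho\gamma$. The equation for $\hat W$ becomes
\[
\pa_\rho\hat W=\mu\int_{s_1}^s(\hat g-\nut\hat W)\,ds' .
\]
This is a linear ordinary differential equation in $\rho$ for a function of $s$, and it has a unique smooth solution. By Duhamel's formula, $\hat W=\int_1^\rho W^{\rho_0}d\rho_0$. Here $W^{\rho_0}$ solves the problem of Lemma \ref{goursat} in $\rho\ge\rho_0$, with boundary value
\[
\Psi(s)=\mu(s,\rho_0)\int_{s_1}^s\hat g(s',\rho_0)\,ds' .
\]
We have $\Psi'=\lambda_q\Psi+\mu\hat g$, and \eqref{BV} gives $|\mu\hat g|\le C\ep\rho_0^{-4/3}|W(s,\gamma(s,\rho_0))|$. For small $\ep$, the weight $\varpi=e^{-4\kappa s}\gamma(s,\rho_0)^{-5}$ satisfies $\varpi'\le-3\kappa\varpi$. Integrating $(\varpi\Psi^2)'$, we get
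\[
\int\varpi(\Psi^2+\Psi'^2)\,ds\le C_\kappa\int\varpi(\mu\hat g)^2ds\le C_\kappa\ep^2\rho_0^{-8/3}[W]^2 .
\]
Lemma \ref{goursat} and Minkowski's inequality now give $[\hat W]\le C_\kappa\ep[W]$. For $\ep$ small in terms of $\kappa$, this term can be absorbed, and so $[W]\le C_\kappa e^{C\ep S}\Kc$.

By \eqref{V0bd}, $\|q^{-2}\hat g\|\le Ce^{C\ep s}\sup_qq^{-5/2}|W|$. One more application of \eqref{en1} yields
\[
\|q^{-2}P\|\le C_\kappa e^{(2\kappa+C\ep)S}\Kc .
\]
Since $\kappa$ is arbitrary, the proof is complete.
\end{proof}

\section{Existence}\label{sec5}

\begin{thm}\label{main}
Suppose that \eqref{wave} satisfies the stable weak null condition with the integer $k$. Let $K=\max\{16,k+5\}$ and $0<\Theta\le1/100$. Then there are $\ep_0,C_0>0$ such that all smooth data at $t=2$ that are supported in $|x|\le1$ and satisfy
\[
\mathring\ep:=\|u(2)\|_{H^{K+1}}+\|\pa_tu(2)\|_{H^K}\le\ep_0
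\]
generate a unique solution $u\in C^\infty([2,\infty)\times\Rbb^3)$ of \eqref{wave}. It vanishes for $q\le1$ and has the following properties.
\begin{enumerate}[(a)]
\item For $t\ge2$ and $q\ge1$,
\[
\sum_{|J|\le K-1}\|\pa Z^Ju(t)\|_{L^2}\le C_0\mathring\ep\,t^\Theta,\qquad|u|+q|\pa u|\le C_0\mathring\ep\,t^{-1+\Theta}q^{1/2}.
\]
\item For every $\omega$ and $S$, the function $U$ in \eqref{Udef} is a $C_0\mathring\ep$-solution of \eqref{asym} on $[0,S]$.
\end{enumerate}
\end{thm}

\begin{proof}
The constant $C$ in Proposition \ref{energy} does not depend on $\delta$, so we may fix $\delta$ with $C\delta\le\theta/64$. There are then $\ep_*>0$ and $T_0>2$ such that, for $\ep\le\ep_*$ and $T\ge T_0$, the assumption \eqref{boot} implies
\begin{equation}\label{improved}
E_{n,m}(T)\le\tfrac12\ep\,T^{\theta_{n,m}}.
\end{equation}
By the local theory, there is a $C_*$ such that, for small $\mathring\ep$, the solution exists on $[2,T_0]$ and satisfies $E_{n,m}(T_0)\le C_*\mathring\ep$. Set $\ep=2C_*\mathring\ep$, and choose $\ep_0$ so small that $\ep\le\ep_*$.

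Then \eqref{improved} holds for $T\le T_0$. By continuity, it holds throughout the interval of existence. This bounds the $H^{K+1}\times H^K$ norm on finite time intervals and, by \eqref{weak}, keeps $|u|+|\pa u|$ small. The solution is therefore global. Statements (a) and (b) follow from \eqref{boot}, \eqref{weak} and Lemma \ref{profile}.
\end{proof}

\begin{cor}\label{cor}
The conclusions of Theorem \ref{main} hold, with $K=16$, for every layered system. If $j_*=0$, then the solution also has the decay rate of a free wave,
\[
|\pa u|\lesssim\mathring\ep\,t^{-1}.
\]
In particular, this is true for $g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u=F(u,\pa u)$ under the bounded weak null condition.
\end{cor}

\begin{proof}
The first statement follows from Proposition \ref{verify} and Theorem \ref{main}. If $j_*=0$, then Theorem \ref{main}(b) and Proposition \ref{verify} give $|V|\lesssim\mathring\ep$. The decay estimate then follows from \eqref{uexp}.
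\end{proof}

\appendix

\section{Conventions and standard facts}\label{app}

Greek indices range over $0,\dots,3$, Latin spatial indices range over $1,2,3$, and repeated tensor indices are summed. The symbol $\Gamma$ denotes any of the rotations $\Omega_{ij}=x_i\pa_j-x_j\pa_i$, the boosts $t\pa_j+x_j\pa_t$, and the scaling field $t\pa_t+r\pa_r$. The symbol $Z$ denotes any $\Gamma$ or $\pa_\alpha$. The commutator $[\Gamma,\pa_\alpha]$ is a constant combination of translations, and $[\Box,\Gamma]$ is $0$ or $2\Box$. The derivatives tangent to the outgoing cones are $\pb_\alpha=\pa_\alpha-\wh_\alpha\pa_t$.

We write $\|\cdot\|_{L^2}$, $\|\cdot\|$ and $\tn{\cdot}$ for the norms of $L^2(\Rbb^3)$, $L^2(dq)$ and $L^2(dq\,d\omega)$, respectively. Thus $\tn{rw}=\|w\|_{L^2}$.

For smooth $w$ supported in $q\ge1$, we use the inequalities
\begin{gather}
q|\pa w|+t|\pb w|\le C\sum|\Gamma w|,\label{Zgain}\\
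|w|\le Ct^{-1}q^{-1/2}\sum_{|J|\le2}\|Z^Jw\|_{L^2},\label{KS}\\
\|q^{-1}w\|_{L^2}\le2\|\pa_rw\|_{L^2}.\label{Hardy3}
\end{gather}
The first two are due to Klainerman \cite{Kl85}; see also \cite[Ch.~6]{Hor}. The third follows by integrating $w^2r^2\pa_r(q^{-1})$ by parts.

For functions of $q$ that vanish for $q\le1$, and for $\beta>0$, we use the Hardy and Sobolev inequalities
\begin{gather}
\|q^{-\beta-1}W\|+\sup q^{-\beta-1/2}|W|\le C\|q^{-\beta}\pa_qW\|,\label{Hardy}\\
\sup q^{1/4}|P|\le C\|q^{-1/4}P\|^{1/2}\bigl(\|q^{-1/4}P\|+\|q^{-1/4}DP\|\bigr)^{1/2}.\label{Sob}
\end{gather}
Suppose that $\pa_sP+\Ac\pa_qP+\nut W=g$, where $P=\pa_qW$, $\nut\ge0$, and $\Ac$ is symmetric with $|\pa_q\Ac|+|\Ac|/q\le c$. Then
\begin{equation}\label{en1}
\frac d{ds}\|q^{-\beta}P\|\le Cc\,\|q^{-\beta}P\|+\|q^{-\beta}g\| .
\end{equation}
This follows by pairing with $q^{-2\beta}P$, since $\int_1^{q_1}q^{-2\beta}\langle W,\pa_qW\rangle\,dq\ge0$ for every $q_1$. When $\Ac$ is scalar, the integrals may be stopped at an integral curve of $\pa_s+\Ac\pa_q$, so that no decay as $q\to\infty$ is needed.

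Finally, we use the local theory for symmetric systems; see \cite{HKM} and \cite[Ch.~6]{Hor}. Smooth, compactly supported data for which $|u|+|\pa u|$ is small generate a unique smooth local solution of \eqref{wave}. It can be continued for as long as $|u|+|\pa u|$ stays small and the $H^{K+1}\times H^K$ norm stays bounded. On any fixed time interval, sufficiently small data give a solution whose norm is bounded by a constant multiple of the norm of the data. The solution vanishes for $q\le1$, by the energy inequality for $\Box$ on backward light cones, because the right side of \eqref{wave} is locally $O(|u|+|\pa u|)$.

\end{document}
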